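\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfv}{\mathbf{v}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Del Pezzo surfaces of degree two]{The frequency of the Brauer--Manin obstruction on del Pezzo surfaces of degree two}
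\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification} 14G12 (primary), 11G35, 11E20, 11N36, 14J26 (secondary).}

\begin{abstract}
Among all del Pezzo surfaces $w^2=F(x,y,z)$ of degree two with integer coefficients bounded by $B$, we show that the number with a Brauer--Manin obstruction to the Hasse principle is $B^{9+o(1)}$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A del Pezzo surface $X$ of degree two over $\QQ$ is a double cover of the projective plane branched along a smooth quartic curve. Like the del Pezzo surfaces of degrees three and four, and unlike those of all other degrees, it may \emph{fail the Hasse principle}: the set $X(\bfA_\QQ)$ of adelic points can be non-empty while $X(\QQ)$ is empty. The subject of this paper is how often this happens.

Global reciprocity confines $X(\QQ)$ to the set $X(\bfA_\QQ)^{\Br}$ of adelic points orthogonal to the Brauer group $\Br X$. When $X(\bfA_\QQ)\neq\emptyset$ and $X(\bfA_\QQ)^{\Br}=\emptyset$, one speaks of a \emph{Brauer--Manin obstruction to the Hasse principle}. Colliot-Th\'el\`ene and Sansuc \cite{CTS80} conjectured that a geometrically rational surface can fail the Hasse principle in no other way. We refer to \cite{CTS26} for recent progress in degree four.

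The frequency of the obstruction has mostly been studied for equations of a special shape. De la Bret\`eche and Browning \cite{BB14} treated a family of Ch\^atelet surfaces, and Jahnel and Schindler \cite{JS16} a family of quartic del Pezzo surfaces. Our starting point is the work of Mitankin and Salgado \cite{MS22}. They considered quartic del Pezzo surfaces depending on five coefficients of size at most $B$, and proved that $O(B^{9/2})$ of them fail the Hasse principle. In degree two, the Brauer group was analysed by Kresch and Tschinkel \cite{KT04} and by Corn \cite{Cor07}, and Shaw \cite{Sha24} found an asymptotic formula for the number of obstructed \emph{diagonal} surfaces.

Much less is known when all the coefficients vary. General principles \cite{BBL16}, \cite{Bri18} show that obstructions are rare, but do not say how rare. For cubic surfaces, which have twenty coefficients, Browning and Zanoli \cite[Thm.~1.3]{BZ26} have recently bounded the number of obstructed surfaces by $O(B^{19})$. The difficulty is that the generic surface has no non-constant Brauer class. One must count the points of a thin set, and there is no formula for the obstructing class in terms of the coefficients.

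Here we determine the exponent for the complete family in degree two. For a quartic form $F\in\ZZ[x,y,z]$ which defines a smooth curve $\Gamma\subset\PP^2$, let
\[
X_F:\quad w^2=F(x,y,z)\quad\subset\PP(1,1,1,2).
\]
Every del Pezzo surface of degree two over $\QQ$ has such an equation. Let $|F|$ be the largest absolute value of a coefficient of $F$. The number of these forms with $|F|\le B$ is asymptotic to $(2B)^{15}$. We put
\[
N(B)=\#\{F\ :\ |F|\le B,\ X_F(\bfA_\QQ)\neq\emptyset\mbox{ and }X_F(\bfA_\QQ)^{\Br}=\emptyset\}.
\]
The classical estimate for thin sets \cite[Ch.~13]{Ser97} gives $N(B)\ll B^{29/2}\log B$.

\begin{theorem}\label{thm:upper}
For every $\varepsilon>0$ we have $N(B)\ll_\varepsilon B^{9+\varepsilon}$.
\end{theorem}

The exponent $9$ cannot be lowered.

\begin{theorem}\label{thm:lower}
For all sufficiently large $B$ we have
\[
N(B)\gg\frac{B^9}{\log B}.
\]
\end{theorem}

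Both theorems are unconditional. In particular $\gg B^9/\log B$ of the surfaces with $|F|\le B$ fail the Hasse principle. We do not prove the conjecture of Colliot-Th\'el\`ene and Sansuc for these surfaces. If it holds, then the total number of failures is $B^{9+o(1)}$. We also leave open the existence of an asymptotic formula.

The proof of Theorem~\ref{thm:upper} begins with the observation, exploited in \cite{BBL16}, \cite{Bri18} and \cite{MS22}, that a class of order two cannot obstruct if it takes both values at some place. Applying it along curves of genus one, we find that an obstructed surface satisfies
\[
F=c(Q_1^2-Q_0Q_2)\qquad\mbox{or}\qquad F=\det M
\]
over $\QQ$, where the $Q_i$ are quadratic forms and $M$ is a symmetric $4\times4$ matrix of linear forms. Eighteen coefficients of size $B^{1/2}$ account for the exponent $9$. However, the $Q_i$ can have very large coefficients and denominators which cancel in $F$, and this is the main problem. We solve it by showing that the \emph{adjugates} of the conics $s^2Q_0+2stQ_1+t^2Q_2$ remain small, and by counting those instead.

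For Theorem~\ref{thm:lower} we need the large prime factors of the resultant of $Q_0,Q_1,Q_2$, a form of degree twelve, to split in $\QQ(\sqrt c)$. Rather than sieve for this condition, we choose $c$ after the $Q_i$. We arrange that the sum of the local invariants is a non-degenerate quadratic form in $c$, so that it cannot vanish on a subspace of small codimension.

The two types of Brauer class are found in Section~\ref{sec:Brauer}. We construct integral models for them in Section~\ref{sec:models} and evaluate them at local points in Section~\ref{sec:local}. Sections~\ref{sec:conics} and \ref{sec:nets} count the surfaces of each type, and Section~\ref{sec:proofs} completes the proofs.

\subsection*{Notation}
A quadratic form is identified with its symmetric matrix, and is \emph{integral} if this matrix has integer entries. Its adjugate is denoted by $\adj$. For a polynomial or a matrix, $|\cdot|_v$ is the largest $v$-adic absolute value of a coefficient, and $|\cdot|=|\cdot|_\infty$. A bar over a form or a point denotes reduction modulo $p$. We fix a sufficiently large absolute constant $p_0$ and call a prime \emph{large} if it exceeds $p_0$. We write $A\lesssim A'$ if $A\ll_\varepsilon B^\varepsilon A'$ for every $\varepsilon>0$. Thus a non-zero integer of size $B^{O(1)}$ has $\lesssim1$ divisors, and a dyadic decomposition of a range of length $B^{O(1)}$ has $\lesssim1$ parts.

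\section{Description of the Brauer group}\label{sec:Brauer}
In this section $X=X_F$ has a Brauer--Manin obstruction to the Hasse principle. Let $K$ be its canonical class and let $\iota$ be the involution $w\mapsto-w$. The group $\Br X/\Br\QQ\simeq H^1(\QQ,\Pic X_{\overline\QQ})$ is finite.

An obstruction may involve several classes at once. The next lemma selects one. It also recovers Nakahara's theorem \cite{Nak19} that a Brauer group of odd order gives no obstruction on $X$.

\begin{lemma}\label{lem:one}
For each place $v$, let $\ell_v$ be a line over $\QQ_v$ transversal to $\Gamma$, whose preimage $E_v$ in $X$ has a $\QQ_v$-point. Then some $\alpha\in\Br X$ has order two modulo $\Br\QQ$ and is constant on every $E_v(\QQ_v)$.
\end{lemma}

\begin{proof}
Choose an origin $P_v\in E_v(\QQ_v)$ on each of these curves of genus one, and put $\phi(\alpha)=\sum_v\inv_v\alpha(P_v)$. Evaluation factors through the Picard group of $E_v$. Hence
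\[
P\longmapsto\bigl(\alpha\mapsto\inv_v\alpha(P)-\inv_v\alpha(P_v)\bigr)
\]
is a homomorphism from $E_v(\QQ_v)$ to the dual of $\Br X/\Br\QQ$. The images generate the annihilator of the subgroup $\mathcal N$ of classes which are constant on every $E_v(\QQ_v)$. If $\phi$ vanished on $\mathcal N$, we could therefore move finitely many $P_v$ to obtain a point of $X(\bfA_\QQ)^{\Br}$. So $\phi|_{\mathcal N}\neq0$.

Each cycle $P_v+\iota P_v$ is rationally equivalent to the fibre of $X\to\PP^2$ above a fixed rational point. Since $\iota P_v\in E_v(\QQ_v)$, reciprocity gives $2\phi|_{\mathcal N}=0$. Thus $\mathcal N$ has even order.
\end{proof}

Given ternary quadratic forms $Q_0,Q_1,Q_2$ and $\bfv=(s,t)$, we write
\[
Q(\bfv)=s^2Q_0+2stQ_1+t^2Q_2,\qquad\disc Q=Q_1^2-Q_0Q_2.
\]
We call $Q$ a \emph{family of conics}, and let $Q(\bfv,\bfv')$ be its polarisation in $\bfv$. A \emph{net} is a symmetric $4\times4$ matrix $M$ of linear forms in $\bfx=(x,y,z)$.

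\begin{proposition}\label{prop:types}
Up to a constant, the class $\alpha$ of Lemma~\ref{lem:one} has one of the following types.
\begin{enumerate}[label=\emph{(\Roman*)}]
\item $F=c\disc Q$ over $\QQ$, and $\alpha=(c,Q(\bfv)/x^2)$ for every non-zero $\bfv$.
\item $F=\det M$ for a net $M$ over $\QQ$, and $\alpha$ vanishes at a local point above $\bfx\notin\Gamma$ if and only if the quadratic form $M(\bfx)$ is isotropic.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\alpha=\partial D$, where $D\in\Pic X_{\overline\QQ}$ is Galois invariant modulo $2$ and $\partial$ is the connecting map for multiplication by $2$. We use the classical description of the $127$ non-zero classes modulo $2$ and $K$; see \cite[Chs.~6 and 8]{Dol12}. Those with $D\cdot K$ even correspond to the $63$ pairs $\{f,\iota f\}$ of conic classes, where $f+\iota f=-2K$. Those with $D\cdot K$ odd correspond to the $64$ theta characteristics of $\Gamma$, by restricting to the ramification curve and twisting by a power of $\mathcal O(1)$.

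\emph{Suppose that $D\cdot K$ is even.} The pair $\{f,\iota f\}$ is Galois stable. As $\alpha$ is non-constant, its members are conjugate over a quadratic field $\QQ(\sqrt c)$. The four-dimensional subspace $H^0(f)\otimes H^0(\iota f)$ of $H^0(-2K)$ is defined over $\QQ$, and $\iota$ has eigenspaces of dimensions $1$ and $3$ on it. It is therefore spanned by $w$ and three quadratic forms $Q_i$, and the Segre relation reads $w^2=q(Q_0,Q_1,Q_2)$ with $q$ non-degenerate.

The quadric $w^2=q$ is everywhere locally soluble, so it has a rational tangent plane of the form $w=l$. We have $l^2-q=\lambda(l_1^2-cl_2^2)$ for some $\lambda\in\QQ^*$ and linear forms $l_1,l_2$. A tangent plane cuts out two conjugate conics on $X$. Hence $(c,(w-l)/x^2)$ lies in $\Br X$ and corresponds to the cocycle with value $f+K=(f-\iota f)/2$. We may take it to be $\alpha$. Then $\alpha+\iota^*\alpha=(c,l^2-w^2)=(c,\lambda)$. Since $\alpha$ is constant on the $\iota$-stable sets $E_v(\QQ_v)$, the class $(c,\lambda)$ vanishes everywhere locally. Thus $q$ is isotropic, and in a suitable basis $q=c(Q_1^2-Q_0Q_2)$. The planes $Q(\bfv)=0$ are tangent planes too, which gives (I).

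\emph{Suppose that $D\cdot K$ is odd}, and let $\theta$ be the associated theta characteristic. If $\theta$ were odd, then $D$ would be congruent modulo $2$ and $K$ to an exceptional curve. The $56$ exceptional curves are distinct modulo $2$, so this curve would be rational and $\alpha$ would be constant. Hence $\theta$ is even. By Hesse's theorem \cite[\S4]{Bea00}, there is a net $M$ over $\overline\QQ$ with determinant $F$ and cokernel $\theta(1)$. It is unique up to congruence, and its stabiliser in $\GL_4$ is $\pm1$. So the family of quadrics $M(\bfx)=0$ descends to a Severi--Brauer threefold $\mathcal P$ over $\QQ$.

The rulings of these quadrics are parametrised by a quadratic twist $X'$ of $X$, and their lines form a smooth conic bundle over $X'$ \cite[\S3]{HVV11}. Let $\beta\in\Br X'$ be its class. Geometrically the bundle is $\PP(\mathcal E)$, where $c_1(\mathcal E)$ is Galois invariant modulo $2$ on $X'$, and $\beta=\partial c_1(\mathcal E)$.

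To compute $c_1(\mathcal E)$, choose a geometric base point $b$ of the net. It is not a vertex of any member, because $\Gamma$ is smooth. The line $L$ through $b$ in the given ruling defines a section of $\PP(\mathcal E)$, whose normal bundle is congruent to $c_1(\mathcal E)$ modulo $2$. Away from the ramification curve, which has class $-2K$, this normal bundle is the tangent space at $b$ to the other line $\iota L$. On the ramification curve, $\iota L$ joins $b$ to the vertex, so this tangent space is $\ker M\simeq\theta(-2)$. It follows that $c_1(\mathcal E)\equiv D$ modulo $2$ and $K$.

Thus $D$ is invariant modulo $2$ for the Galois actions of both $X$ and $X'$. As $\iota D\equiv D+K$, the twist is trivial, and we may take $\alpha=\beta$. A smooth quadric with rational rulings is the product of its two conics of lines, embedded by $\mathcal O(1,1)$. Hence $\beta+\iota^*\beta=[\mathcal P]$, and as before this class vanishes. So $M$ can be defined over $\QQ$, with $\det M/F$ a square. Rescaling one coordinate gives (II).
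\end{proof}

\section{Integral models}\label{sec:models}
We call $Q$ \emph{equivalent} to $\lambda Q(g\bfv)$, and $M$ equivalent to $\lambda g^TMg$, for invertible $\lambda$ and $g$. These operations change $\alpha$ by a constant. Our choice of representatives is modelled on the minimisation of genus one curves \cite{CFS10}.

\subsection{Families of conics}
\begin{lemma}\label{lem:localQ}
Every family of conics over $\QQ_v$ with non-zero discriminant is equivalent to a family with $|Q|_v=1$ and $|\adj Q|_v\ll_v|\disc Q|_v$, for which
\[
|\disc Q|_v\gg_v1\qquad\mbox{or}\qquad|Q(\bfv,\bfv')|_v\gg_v|\bfv|_v|\bfv'|_v\ \mbox{ for all }\bfv,\bfv'.
\]
If $v=p$ is an odd prime, we can moreover arrange one of the following.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $|\disc Q|_p=1$.
\item $\overline Q=(sl_1+tl_2)^2$ with independent linear forms $l_i$, and $|\adj Q|_p\le|\disc Q|_p$.
\item $Q=s^2P_0+2pstP_1+pt^2P_2$ with $P_i$ integral and $\overline P_0,\overline P_2\neq0$.
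\end{enumerate}
\end{lemma}

\begin{proof}
Among the equivalent families of norm one, choose $Q$ with $|\disc Q|_v$ maximal, up to a factor $2$ if $v=\infty$. By unique factorisation, a non-zero family with zero discriminant over a field of characteristic not $2$ is equivalent either to $s^2P$ or to $(sl_1+tl_2)^2$ with $l_1,l_2$ independent.

Suppose first that $Q$ is close to $(sx+ty)^2$. We scale $Q$, complete the square in $Q_0$, subtract a multiple of $Q_0$ from $Q_1$, and rename $y$. These changes are close to the identity and give
\[
Q_0=x^2+a(y,z),\qquad Q_1=xy+b(y,z),\qquad Q_2=y^2+e(x,y,z),
\]
with $\eta=\max(|a|_v,|b|_v,|e|_v)$ small. Then
\[
\disc Q=-y^2a+2xyb-x^2e+(b^2-ae).
\]
The first three terms have no monomial in common. Hence $|\disc Q|_v\asymp\eta$, while $|\adj Q|_v\ll\eta$. At an odd prime, closeness modulo $p$ is enough and the constants are $1$.

Let $p$ be odd. If (a) fails, then either (b) holds or we may assume that $\overline Q=s^2\overline P_0$. In the latter case $Q$ has the shape (c), since $\overline P_2=0$ would make $Q(s,t/p)$ a better choice.

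Finally let $v$ be arbitrary. Take a convergent sequence of families chosen as above, with discriminants tending to zero. The limit is not equivalent to $s^2P$, for such a family can be made arbitrarily small by $\SL_2(\QQ_v)$, contrary to maximality. So the limit is of the second kind. Near it we have both the bound for $\adj Q$ and the lower bound for $Q(\bfv,\bfv')$. The lemma follows by compactness.
\end{proof}

In case (c), the family $Q(ps,t)/p$ has the same discriminant and the same shape, with $P_0$ and $P_2$ interchanged. We call this operation the \emph{switch} at $p$.

\begin{proposition}\label{prop:modelQ}
There is an absolute constant $c_0\in\ZZ_{>0}$ as follows. For a class of type \emph{(I)} with $|F|\le B$, we can choose $Q$ integral, and coprime positive integers $m$ and $\Delta$, with these properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\disc Q=\pm c_0m\Delta F$, and $m\mid\adj Q$, $m^2\mid\det Q$.
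\item $\prod_{p^2\mid m}|Q(\bfv,\bfv')|_p\gg1$ for all primitive $\bfv,\bfv'\in\ZZ^2$.
\item $\Delta$ is a product of distinct large primes. For $p\mid\Delta$, the family has the shape \emph{(c)} in some basis of $\ZZ_p^2$, with $\overline P_0$ and $\overline P_2$ of rank at least two.
\item There are $W\ge(m\Delta B)^{1/2}$ and a Euclidean norm giving $\ZZ^2$ covolume one, with
\[
|Q(\bfv,\bfv')|\ll W\|\bfv\|\|\bfv'\|,\qquad|\adj Q(\bfv)|\ll m\Delta B\|\bfv\|^4.
\]
Moreover, either $W\ll(m\Delta B)^{1/2}$, or $|Q(\bfv,\bfv')|\gg W\|\bfv\|\|\bfv'\|$ for all $\bfv,\bfv'$.
\item A shortest non-zero $\bfv_1\in\ZZ^2$ has $Q(\bfv_1)\not\equiv0\bmod p$ for every $p\mid\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
At each prime start from Lemma~\ref{lem:localQ}, and let $e$ be the valuation of the constant $\disc Q/F$. Since $F$ is integral, $|\disc Q|_p\le p^{-e}$. Include a large prime in $\Delta$ if it is in case (c), with $e=1$ and both ranks at least two. Let $c_0$ be a sufficiently high power of $\prod_{p\le p_0}p$, and put $j=e-\ord_p(c_0\Delta)$.

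If $j\ge0$, set $\ord_pm=j$. Then $p^j\mid\adj Q$. This follows from the lemma, except at a large prime in case (c) with $j=1$. There we switch, if necessary, so that $\overline Q$ has rank one. The identity $\adj(\adj Q)=(\det Q)Q$ now gives $p^{2j}\mid\det Q$. If $j\ge2$, then a large prime is in case (b), and a small prime satisfies the second alternative of the lemma. This gives (ii).

If $j<0$, multiply $Q$ by the power of $p$ which brings $j$ into $\{0,1\}$, and take this new value for $\ord_pm$. Now $p\mid Q$, so the divisibilities in (i) hold.

No change is needed at almost all primes. Since $\ZZ$ has class number one, a single equivalence over $\QQ$ realises all these local choices, up to $\ZZ_p^*\times\GL_2(\ZZ_p)$. Property (iv) is the lemma at $v=\infty$.

The switch at $p\mid\Delta$ replaces $\ZZ^2$ by the sublattice on which $Q(\bfv)\equiv0\bmod p$, and multiplies the Euclidean norm by $p^{-1/2}$. It preserves (i)--(iv). Among the finitely many lattices obtained by switching, one with the least first minimum satisfies (v).
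\end{proof}

\subsection{Nets}
\begin{lemma}\label{lem:null}
Let $M$ be a symmetric $n\times n$ matrix of linear forms over a perfect field of characteristic not $2$, with $n\in\{3,4\}$ and $\det M=0$. Then either $M$ has a non-zero constant kernel vector, or $M(U,U')=0$ for some subspaces $U\subset U'$ of dimensions $2$ and $n-1$.
\end{lemma}

\begin{proof}
Assume that there is no constant kernel vector, and let $r\le3$ be the generic rank. Write $\bigwedge^rM=\varphi\pi\pi^T$, where the coprime forms in $\pi$ are the Pl\"ucker coordinates of the kernel. Then $2\deg\pi\le r$, so $\deg\pi=1$. The kernels thus move in a linear subspace of the Grassmannian, and they sweep out a linear space $U$ of dimension at least $n-r+1$. Differentiating $M(\bfx)u(\bfx)=0$ shows that every kernel vector is isotropic for every member of the family. Hence $M(U,U)=0$.

This proves the lemma unless $n=4$, $r=3$ and $\dim U=2$. In that case the kernel is spanned by $(l_1,l_2,0,0)$ with $l_1,l_2$ independent. Both $(M_{13},M_{23})$ and $(M_{14},M_{24})$ are constant multiples of $(l_2,-l_1)$, and a linear combination of them vanishes.
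\end{proof}

\begin{proposition}\label{prop:modelM}
There is an absolute constant $c_1\in\ZZ_{>0}$ as follows. For a class of type \emph{(II)} with $|F|\le B$, we can choose $M$ integral with $\det M=(c_1\nu)^2F$, where $\nu$ is a product of distinct large primes, so that:
\begin{enumerate}[label=\emph{(\roman*)}]
\item for $p\mid\nu$ there is a basis of $\ZZ_p^4$ in which
\[
M=\begin{pmatrix}M'&pM''\\pM''^T&pM'''\end{pmatrix}
\]
with integral $2\times2$ blocks, and neither $\overline{M'}$ nor $\overline{M'''}$ has a constant isotropic vector over $\FF_p$;
\item $|g^TMg|\ll(\nu^2B)^{1/4}$ for some $g\in\SL_4(\RR)$.
\end{enumerate}
For $p\mid\nu$, the form $\overline F$ is non-zero and equals $\det\overline{M'}\det\overline{M'''}$ up to a square constant. The roles of $M'$ and $M'''$ may be interchanged at any such prime.
\end{proposition}

\begin{proof}
Let $p$ be odd. Choose an equivalent net over $\ZZ_p$ with $\ord_p(\det M/F)=2j$ minimal, and suppose that $j\ge1$. The reduction has no totally isotropic subspace $\langle e_1,e_2,e_3\rangle$. Otherwise we could replace $e_4$ by $pe_4$ and divide by $p$, which lowers $j$.

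If $\overline M(e_i,e_k)=0$ for $i\le2$ and $k\le3$, replace $e_3,e_4$ by $pe_3,pe_4$ and divide by $p$. This preserves $j$ and puts $e_3$ in the kernel. By Lemma~\ref{lem:null}, we may therefore assume that $\overline M$ has a non-zero constant kernel.

Suppose that this kernel is a line $\langle e_1\rangle$. Then $p^2\nmid M_{11}$, or we could replace $e_1$ by $e_1/p$. Since $p^2\mid\det M$, the complementary $3\times3$ block is singular modulo $p$. Lemma~\ref{lem:null} gives it a totally isotropic plane, and with $e_1$ this spans a forbidden subspace.

So the kernel is a plane, and $M$ has the stated shape. Replacing $e_1,e_2$ by $pe_1,pe_2$ and dividing by $p$ interchanges $M'$ and $M'''$. A constant isotropic vector for either block would again give a forbidden subspace. In particular their determinants are non-zero modulo $p$. As $\det M\equiv p^2\det M'\det M'''\bmod p^3$, we obtain $j=1$ and the assertion about $\overline F$.

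Now let $v\in\{2,\infty\}$. By Lemma~\ref{lem:null}, a net with zero determinant can be made arbitrarily small by $\SL_4(\QQ_v)$, using a diagonal subgroup with weights $(-3,1,1,1)$ or $(-2,-2,1,3)$. The compactness argument of Lemma~\ref{lem:localQ} shows that every net with non-zero determinant is equivalent to one with $|M|_v=1$ and $|\det M|_v\gg1$. This gives (ii), and bounds $j$ from above at $2$.

Let $\nu$ be the product of the large primes with $j=1$. By passing to sublattices, we raise $j$ to $0$ at the other large primes and to a fixed value at each small prime. The local choices are then realised over $\QQ$ as before.
\end{proof}

\section{Local points}\label{sec:local}
\subsection{Evaluation at large primes}
Let $X_F$ be obstructed. We now specify the lines in Lemma~\ref{lem:one}. They are all transversal to $\Gamma$ and depend only on $F$. Let $p$ be large with $\overline F\neq0$.
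\begin{enumerate}[label=(\Alph*)]
\item If $\overline F$ is not a non-residue times a square, choose $\ell_p$ with reduction transversal to the reduced curve underlying $\overline F=0$. Then $E_p(\QQ_p)\neq\emptyset$ by Weil's bound.
\item If $\overline F=uG^2$ with $u$ a non-residue, choose a primitive $\bfx_0\in\ZZ_p^3$ with $F(\bfx_0)$ a non-zero square. Necessarily $G(\overline\bfx_0)=0$. Take $\ell_p$ through $\bfx_0$. If $\overline\bfx_0$ is a smooth point of $G=0$, require the reduction of $\ell_p$ to be transversal to $G=0$ there.
\end{enumerate}
At the other places choose any line allowed by Lemma~\ref{lem:one}. Let $\alpha$ be the resulting class.

\begin{proposition}\label{prop:local}
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $\alpha$ has type \emph{(I)} and $p\mid\Delta$, then $\overline P_0$ and $\overline P_2$ are proportional of rank two, and $\overline P_1$ vanishes at their singular point.
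\item If $\alpha$ has type \emph{(II)}, we can arrange that $\nu=\nu_1\nu_2$, where the matrices $\overline M(\bfx)$ span a space of dimension $i$ for $p\mid\nu_i$. For $p\mid\nu_1$, the form $\overline F$ is divisible by the square of a linear form. For $p\mid\nu_2$, it is a constant times the square of a singular quadratic form.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be the Legendre symbol. In type (II), include $p$ in $\nu_1$ if one of $\overline{M'},\overline{M'''}$ is a linear form times a constant matrix, and make this block $M'$. These primes have the required properties. At the other primes dividing $\nu$, both determinants have rank at least two. Indeed, a pencil of binary quadratic forms whose determinant has rank at most one has a common zero.

At all the primes left to consider, $\overline F$ is therefore a constant times $G_1G_2$, with $G_i$ quadratic of rank at least two. Here $(G_1,G_2)$ is $(\overline P_0,\overline P_2)$ or $(\det\overline{M'},\det\overline{M'''})$. At a point above $\bfx$ with $\overline F(\overline\bfx)\neq0$, the value of $\alpha$ changes with $\chi(G_1(\overline\bfx))$. In type (I) this holds because $\ord_pc$ is odd. In type (II) it holds because $M(\bfx)$ is isotropic exactly when its two binary residue forms are.

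In case (A), both $G_i$ are separable on the reduction of $\ell_p$. Summing over the $\FF_p$-points of this line, we obtain
\[
\sum(1+\chi(\overline F))(1\pm\chi(G_1))\ge p-O(\sqrt p).
\]
So $\alpha$ is not constant on $E_p(\QQ_p)$, a contradiction. Hence we are in case (B), and $G_1,G_2$ are both proportional to $G$.

In type (II), the ratio $G_1/G_2$ is a non-residue. If $G$ had rank three, both $G_i$ would be equivalent to $xz-y^2$, and comparing discriminants would make this ratio a residue. So $G$ has rank two, which proves (ii).

In type (I), $F$ is a unit times $pP_1^2-P_0P_2$. Since $F(\bfx_0)$ is a square, $\overline P_1(\overline\bfx_0)=0$. It remains to show that $\overline\bfx_0$ is a singular point of $G=0$. Suppose not. Parametrise the residue disc of $\bfx_0$ on $\ell_p$ by $\xi\in p\ZZ_p$, so that $P_0$ is $\xi$ times a unit. By Hensel's lemma, $F$ is a non-square unit times $(\xi-\xi_1)(\xi-\xi_2)$ on this disc. The roots are distinct and have positive valuation. Setting $\xi=0$ shows that $\xi_1\xi_2$ is zero or has odd valuation.

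If the roots had equal valuation, then $(\xi-\xi_1)(\xi-\xi_2)$ would always be a square or have odd valuation. This contradicts the choice of $\bfx_0$. So the roots lie in $\QQ_p$, say with $\ord_p\xi_1<\ord_p\xi_2$. Take $\xi=\xi_1\eta$ with $\eta$ and $\eta-1$ units. Then $F$ is a square if $\chi(\eta(\eta-1))=-1$. As $p$ is large, this is compatible with either value of $\chi(\eta)$. Thus $\alpha=(c,P_0)$ is not constant on $E_p(\QQ_p)$, a contradiction.
\end{proof}

\subsection{Degenerate reductions}
\begin{lemma}\label{lem:degenerate}
Consider the forms $F$ with $|F|\le B$ for which there are coprime products $n_1,n_2$ of distinct large primes with the following properties: $n_1^6n_2^9>B^6$; for $p\mid n_1$, the square of a linear form divides $\overline F$; for $p\mid n_2$, the form $\overline F$ is a constant times the square of a singular quadratic form. Their number is $\lesssim B^9$.
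\end{lemma}

\begin{proof}
The two conditions define cones of dimensions $8$ and $5$. By Noether normalisation, there are independent integral linear forms $\xi_1,\dots,\xi_{15}$ in the coefficients of $F$, and fixed polynomials $H_j,G_j$ monic in $\xi_j$, such that
\[
n_1\mid H_j(\xi_1,\dots,\xi_8,\xi_j)\quad(j>8),\qquad n_2\mid G_j(\xi_1,\dots,\xi_5,\xi_j)\quad(j>5).
\]
A pair with $n_1n_2\le B$ therefore contributes $\lesssim B^{15}n_1^{-7}n_2^{-10}$. The sum over such pairs is $\lesssim B^9$.

Suppose that $n_2\le B<n_1n_2$. There are $O(B^8)$ forms at which every $H_j$ vanishes. If some $H_j$ does not, we choose $n_2,\xi_1,\dots,\xi_8,\xi_j$ in $\lesssim\sum_{n_2}B^5(B/n_2)^4\ll B^9$ ways. Then $n_1$ divides a known non-zero integer, and the other coordinates lie in $\lesssim1$ classes modulo $n_1n_2>B$. If $n_2>B$, the same argument with the $G_j$ gives $\lesssim B^6$ forms.
\end{proof}

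\section{Surfaces with a family of contact conics}\label{sec:conics}
\subsection{Ternary forms}
All integers in this subsection have size $B^{O(1)}$. We say that $a$ is \emph{essentially prime} to $n$ if no large prime divides both, and $\ord_pa\ll1$ for $p\le p_0$.

\begin{lemma}\label{lem:generic}
Let $P$ be a primitive integer polynomial of bounded degree $d<p_0/2$ in a bounded number of variables, and let $n\neq0$. There is an integer point $\mathbf u$ with $|\mathbf u|\lesssim1$ such that $P(\mathbf u)$ is essentially prime to $n$ and $|P(\mathbf u)|\gtrsim|P|$.
\end{lemma}

\begin{proof}
We specialise one variable at a time. Regard the coefficients with respect to the other variables as polynomials in $u_1$. At each small prime, fix a class for $u_1$ modulo a bounded power of $p$ on which one of these polynomials has bounded valuation. At each large $p\mid n$, avoid the at most $d$ roots of one which is non-zero modulo $p$. At infinity, avoid the $O(1)$ integers within $1/2$ of a root of the largest one. If $n$ has $\omega$ prime factors, inclusion--exclusion leaves $\gg U2^{-\omega}-O((d+1)^\omega)$ integers in $[1,U]$. So we can take $u_1\lesssim1$. Divide by the content and repeat.
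\end{proof}

Applying the lemma to a product, we can treat several polynomials at once.

Let $P$ be a non-singular integral ternary form. Let $P'$ and $R'$ be the primitive parts of $P$ and $\adj P$. There are non-zero integers $\mu,\sigma$ with
\begin{equation}\label{eq:adj}
\adj P'=\mu R',\qquad\adj R'=\sigma P',\qquad\det P'=\mu^2\sigma.
\end{equation}
We say that $P$ is \emph{in good position} if $R'_{11}$ is essentially prime to $\sigma$, if $P'_{33}$ is essentially prime to $\mu R'_{11}$, and if
\[
|R'_{11}|\gtrsim|R'|,\qquad|P'_{33}|\gtrsim|P'|,\qquad R'_{22}\neq0.
\]
The second part of the next lemma is in the spirit of Gauss's theory of representations of binary forms by ternary forms.

\begin{lemma}\label{lem:ternary}
\begin{enumerate}[label=\emph{(\roman*)}]
\item Some $\gamma\in\SL_3(\ZZ)$ with $|\gamma|\lesssim1$ puts $P$ in good position. Given also $n\neq0$ and an integral form $T$ of rank at least two, we can ensure that $|T_{33}|\gtrsim|T|$, and that $T_{33}$ and $(\adj T)_{11}$, divided by the contents of $T$ and $\adj T$ respectively, are essentially prime to $n$.
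\item There are $\lesssim1$ forms $P$ in good position for which the upper left $2\times2$ block of $\adj P$ is given.
\end{enumerate}
In particular, for given $m$ and $Z\gg1$, there are $\lesssim Z^3$ non-singular integral $P$ with $m\mid\adj P$ and $|\adj P|\ll mZ$.
\end{lemma}

\begin{proof}
(i) Take for $\gamma$ a fixed product of elementary matrices with indeterminate entries which maps onto $\SL_3$ over every field. After removing contents, the five entries in question become polynomials of bounded content, with sizes comparable to those of their matrices. Lemma~\ref{lem:generic} makes all five essentially prime to $n\mu\sigma$ and of the required size.

It remains to make $P'_{33}$ essentially prime to $R'_{11}$. Replace $e_3$ by $e_3+je_2$, which fixes the $(1,1)$ entries of the adjugates. The new $P'_{33}$ is $P'_{33}+2jP'_{23}+j^2P'_{22}$. The content of this polynomial divides both $P'_{33}$ and $2\det P'$, so it is bounded. Apply Lemma~\ref{lem:generic}, with modulus $n\mu R'_{11}$, to the primitive parts of $P'_{33}$, $T_{33}$ and $R'_{22}$ as polynomials in $j$.

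(ii) The content of $P$ and the integer $\mu$ divide $(\adj P)_{11}\neq0$. We may thus fix them, and with them $(a,b,h)=(R'_{11},R'_{22},R'_{12})$. From \eqref{eq:adj} we have
\begin{gather*}
\sigma P'_{33}=ab-h^2,\qquad P'_{22}P'_{33}-P_{23}'^2=\mu a,\\
hR'_{13}-aR'_{23}=\sigma P'_{23},\qquad aR'_{33}-R_{13}'^2=\sigma P'_{22}.
\end{gather*}
The first equation leaves $\lesssim1$ choices for $\sigma$ and $P'_{33}$, and shows that $\gcd(a,h)\ll1$. The second leaves $\lesssim1$ classes for $P'_{23}$ modulo $P'_{33}$, hence $\lesssim1$ values, and then determines $P'_{22}$. The third leaves $O(1)$ classes for $R'_{13}$ modulo $a$, hence $\lesssim1$ values, and then determines $R'_{23}$. The fourth determines $R'_{33}$.
\end{proof}

For singular forms we use the theorem of Eskin and Katznelson \cite{EK95}: there are $O(Z^3\log Z)$ singular integral symmetric $3\times3$ matrices of size at most $Z$, for $Z\ge2$.

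\subsection{The count}
\begin{proposition}\label{prop:countI}
There are $\lesssim B^9$ obstructed surfaces with $|F|\le B$ for which $\alpha$ has type \emph{(I)} and $\Delta\le B^{2/3}$.
\end{proposition}

\begin{proof}
Take $Q$ as in Proposition~\ref{prop:modelQ}, and put $R=\adj Q/m$ and $g=\det Q/m^2$. These are integral of degrees $4$ and $6$ in $\bfv$, and $\adj R=gQ$. The conic bundle $Q(\bfv)(\bfx)=0$ in $\PP^1\times\PP^2$ is geometrically isomorphic to the smooth surface $X_F$. So the sextic $g$ is separable.

\emph{Step 1: congruences and sizes.} Let $p\mid\Delta$, and use the coordinates of Lemma~\ref{lem:localQ}(c). By Proposition~\ref{prop:local}(i), the prime $p$ divides $\det P_0$ and $\operatorname{tr}(P_i\adj P_0)$ for $i=1,2$. Expanding the determinant gives
\begin{equation}\label{eq:cong}
Q(s,t)\equiv s^2P_0\bmod p,\qquad\det Q(s,t)\equiv s^6\det P_0\bmod p^2.
\end{equation}
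Since $\overline P_2$ is proportional to $\overline P_0$, we see in the same way that
\[
\det Q(s,t/\sqrt p)=\det(s^2P_0+2\sqrt p\,stP_1+t^2P_2)\equiv0\bmod p.
\]
The discriminant of a binary sextic has degree $10$ and weight $30$. Hence the discriminant of $g$ is a non-zero multiple of $\Delta^{25}$.

On the other hand, $|g(\bfv)|\ll(\Delta B)^2W^{-1}\|\bfv\|^6$. In the first alternative of Proposition~\ref{prop:modelQ}(iv) this is the trivial bound, and in the second it follows from $\adj R=gQ$. Therefore $\Delta^{5/2}\ll(\Delta B)^2/W$, and so
\begin{equation}\label{eq:W}
(m\Delta B)^{1/2}\le W\ll B^2\Delta^{-1/2}.
\end{equation}

Extend $\bfv_1$ to a reduced basis $\bfv_1,\bfv_2$. From now on $Q_0,Q_1,Q_2$ and the coefficients $g_j$ of $s^{6-j}t^j$ in $g$ refer to this basis. Define $\tau$ by $|Q_0|=W/\tau$. Then $1\ll\tau\ll W$, and
\begin{equation}\label{eq:sizes}
\begin{gathered}
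|R(\bfv_1)|\ll\frac{\Delta B}{\tau^2},\qquad|R(\bfv_2)|\ll\Delta B\tau^2,\qquad|g_j|\ll\frac{(\Delta B)^2\tau^{j-3}}{W},\\
|Q_1|\ll W\ll\max\bigl(|Q_1|,(m\Delta B)^{1/2}\bigr).
\end{gathered}
\end{equation}
In the first alternative these follow from $|Q_i|\ll W\tau^{i-1}$. In the second they follow from $\tau\asymp\|\bfv_1\|^{-2}\asymp\|\bfv_2\|^2$. In both cases they persist when $\bfv_2$ is replaced by $\bfv_2+j\bfv_1$ with $j\ll\tau$. Thus each $F$ gives $\gg\tau$ triples $(Q_0,Q_1,Q_2)$ which satisfy \eqref{eq:sizes} and have $\det Q_2\neq0$.

We now fix dyadic ranges for $W$, $\tau$ and $\Delta$, fix the sign in Proposition~\ref{prop:modelQ}(i), and count the tuples $(Q_0,m,\Delta,Q_2,Q_1)$.

\emph{Step 2: there are $\lesssim W^2\Delta^2B^2\tau^{-5}$ choices for $(Q_0,m,\Delta)$.} Suppose that $Q_0$ is non-singular. There are $O(W^2/\Delta B)$ values of $m$. For each of them, Lemma~\ref{lem:ternary} gives $\lesssim(\Delta B/\tau^2)^3$ forms $Q_0$. Finally $\Delta$ divides $\det Q_0$. This is satisfactory.

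Suppose that $Q_0$ is singular. Since $g$ is separable, $Q_0$ has rank two and $g_1\neq0$. By \eqref{eq:cong} and Proposition~\ref{prop:modelQ}(v), we have $\Delta^2\mid g$. The bound for $g_1$ then gives $W\ll B^2/\tau^2$. There are $\lesssim(W/\tau)^3$ forms $Q_0$, and $m$ divides $\adj Q_0\neq0$. Allowing every $\Delta$ in its range, we obtain $\lesssim\Delta W^3\tau^{-3}\ll W^2\Delta B^2\tau^{-5}$ choices.

\emph{Step 3: there are then $\lesssim B^3\tau^6\min(1,B/W)$ choices for $Q_2$.} Apply Lemma~\ref{lem:ternary}(i) with $P=Q_2$, $T=Q_0$ and $n=m\Delta$. There are $\lesssim1$ possible changes of variable, and they affect sizes by factors $\lesssim1$. Write $A_i=(Q_i)_{33}$. We may thus assume that $Q_2$ is in good position, that $|A_0|\gtrsim W/\tau$, that $A_0R(\bfv_1)_{11}$ is prime to $\Delta$, and that $\prod_{p^2\mid m}|A_0|_p\gg1$.

By Lemma~\ref{lem:ternary}(ii), it suffices to count the entries $a,b,h$ of $R(\bfv_2)$ in positions $(1,1),(2,2),(1,2)$. They are $\lesssim\Delta B\tau^2$, and
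\begin{equation}\label{eq:abh}
ab-h^2=g_6A_2,\qquad ab\neq0.
\end{equation}
By \eqref{eq:cong}, we have $\Delta\mid g_0$, and there is a class $u$ modulo $\Delta$ with
\[
Q_2\equiv uQ_0,\quad R(\bfv_2)\equiv u^2R(\bfv_1)\bmod\Delta,\qquad g_6\equiv u^3g_0\bmod\Delta^2.
\]
So $u$ determines $a,b,h$ modulo $\Delta$, and it determines $ab-h^2$ modulo $\Delta^2$. Given $u$, there are $\lesssim(B\tau^2)^2$ pairs $(a,h)$. After that, $b$ is known modulo $\Delta^2/\gcd(u,\Delta)$. Since $\Delta\le B$, the number of triples is
\[
\lesssim\sum_{u\bmod\Delta}B^3\tau^6\,\frac{\gcd(u,\Delta)}{\Delta}\lesssim B^3\tau^6.
\]

For the second bound, let $k=F(0,0,1)$. Then $|k|\lesssim B$, and $k\neq0$ because $X_F(\QQ)=\emptyset$. We have
\[
A_1^2-A_0A_2=\pm c_0m\Delta k.
\]
For given $k$, the number of classes for $A_1$ modulo $A_0$ is $\lesssim d$, where $d$ is the largest integer whose square divides $\gcd(A_0,c_0m\Delta k)$. Our condition at the primes with $p^2\mid m$ gives $d\ll\gcd(A_0,k)$. Also $|A_1|\lesssim\tau|A_0|$. Summing over $k$, we find $\lesssim B\tau$ values of $A_2$, and each determines $u$. By \eqref{eq:W} and \eqref{eq:sizes}, there are then $\lesssim B^2\tau^3/W$ values of $g_6$ and $\lesssim B\tau^2$ values of $h$. Finally \eqref{eq:abh} leaves $\lesssim1$ pairs $(a,b)$. The total is $\lesssim B^4\tau^6/W$.

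\emph{Step 4: there are then $\lesssim(1+B/W)^6$ choices for $Q_1$.} Fix one solution $Q_1'$, belonging to $F'$. Any other solution satisfies
\[
(Q_1-Q_1')(Q_1+Q_1')=\pm c_0m\Delta(F-F').
\]
Suppose that $Q_1\neq\pm Q_1'$. By Gauss's lemma, $Q_1-Q_1'=m_1U$ and $Q_1+Q_1'=m_2V$ for integer polynomials $U,V$, where $m_1m_2=m\Delta$ and $|U||V|\ll B$. Fix $m_1$ and $m_2$. We have $m_2V-m_1U=2Q_1'$. The square of $\gcd(m_1,m_2)$ divides $m$, so this gcd is bounded by Proposition~\ref{prop:modelQ}(ii). Thus $U$ lies in $O(1)$ classes modulo $m_2$, and $V$ lies in $O(1)$ classes modulo $m_1$.

The product of $|U|/m_2$ and $|V|/m_1$ is $O(B/m\Delta)$. Moreover one of $m_1|U|$ and $m_2|V|$ is $\gg|Q_1'|$. These two facts and \eqref{eq:sizes} give
\[
\min\left(\frac{|U|}{m_2},\frac{|V|}{m_1}\right)\ll\frac{B}{\max(|Q_1'|,(m\Delta B)^{1/2})}\ll\frac BW.
\]
Either of $U$ and $V$ determines $Q_1$, and the claim follows.

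We multiply the bounds of Steps 2--4 and divide by the multiplicity $\tau$ found in Step 1. The number of $F$ in our ranges is
\[
\lesssim W^2\Delta^2B^5\min(1,B/W)(1+B/W)^6.
\]
If $W\le B$, this is $\ll\Delta^2B^{11}/W^4\ll B^9$ by \eqref{eq:W}. If $W>B$, it is $\ll W\Delta^2B^6\ll B^8\Delta^{3/2}\ll B^9$.
\end{proof}

\section{Surfaces with a net of quadrics}\label{sec:nets}
\begin{proposition}\label{prop:countII}
There are $\lesssim B^{26/3}$ obstructed surfaces with $|F|\le B$ for which $\alpha$ has type \emph{(II)} and $\nu_1^6\nu_2^9\le B^6$.
\end{proposition}

\begin{proof}
Put $Y=(\nu^2B)^{1/4}$. By Proposition~\ref{prop:modelM}(ii) and lattice reduction, there is a basis $e_1,\dots,e_4$ of $\ZZ^4$ in which
\begin{equation}\label{eq:box}
|M_{ij}|\ll Yt_it_j,\qquad t_1\le t_2\le t_3\le t_4,\qquad t_1t_2t_3t_4\asymp1.
\end{equation}
If $M(\bfx)$ vanished on $\langle e_1,e_2\rangle$ for a non-zero $\bfx\in\QQ^3$, then its determinant would be a square and $X_F$ would have a rational point. Hence the linear forms $M_{11},M_{12},M_{22}$ are independent. In particular $Yt_1^2\gg1$. We may therefore fix dyadic ranges for the $t_i$ and for $\nu_1,\nu_2$.

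The bounds \eqref{eq:box} persist when we add $O(t_j/t_i)$ times $e_i$ to $e_j$ for $i<j$. Since the stabiliser of $M$ is $\pm1$, each $F$ gives $\gg\delta$ nets in this box, where
\[
\delta=\prod_{i<j}\frac{t_j}{t_i}\asymp(t_1^3t_2^2t_3)^{-2}.
\]

Choose a primitive $\mathbf z\in\ZZ^3$ with $M(\mathbf z)\equiv0\bmod\nu_2$. Apply Lemma~\ref{lem:generic} to the primitive part of
\[
F(\bfx_1)\det(\bfx_1,\bfx_2,\mathbf z)\det(\bfx_1,\bfx_2,\bfx_3).
\]
We obtain independent vectors $\bfx_k$ of size $\lesssim1$ such that $F(\bfx_1)$ is prime to $\nu$, and such that $M(\bfx_1),M(\bfx_2)$ span the net modulo each $p\mid\nu$. We fix these vectors and count the matrices $N_k=M(\bfx_k)$.

There are $\lesssim Y^{10}$ choices for $N_1$, and $\nu_1,\nu_2$ divide $\det N_1\neq0$. Modulo $p\mid\nu_1$, every member of the net is a multiple of $N_1$. Modulo $p\mid\nu_2$, every member annihilates the two-dimensional kernel of $N_1$. So the net lies in a known sublattice of $\ZZ^{10}$ of index $\nu_1^9\nu_2^7$. Once $N_2$ has been chosen, it lies in a known sublattice of index $\nu_1^9\nu_2^8$.

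Let $\Lambda$ be either lattice. Its projection to the entries $(1,1),(1,2),(2,2)$ contains three independent points of our box, coming from the $N_k$. The number of points of this projection in the box is thus bounded by a constant times volume over covolume. The kernel of the projection contains $\nu\ZZ^7$, so it has a triangular basis with diagonal entries at most $\nu$. With $\rho=\max(1,\nu/Y)$, it follows that the number of points of $\Lambda$ in the box is
\[
\lesssim\frac{Y^{10}\rho^7\,\Pi}{[\ZZ^{10}:\Lambda]},\qquad\Pi=\prod_{i\le j,\ j\ge3}\max\left(1,\frac1{t_it_j}\right).
\]
Since $t_2t_4\gg1$, only the entries $(1,3),(1,4),(2,3),(3,3)$ matter, and
\[
\Pi\asymp\begin{cases}t_2/t_1&\mbox{if }t_2t_3\ge1,\\(t_1t_2t_3^2)^{-1}&\mbox{if }t_2t_3<1\le t_3,\\(t_1t_2t_3^4)^{-1}&\mbox{if }t_3<1.\end{cases}
\]
In these three cases $\Pi\delta^{-1/2}$ has the order of $t_1^2t_2^3t_3$, $t_1^2t_2/t_3$ and $t_1^2t_2/t_3^3$ respectively. Each is $O(1)$. The number of $F$ is therefore
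\[
\lesssim\delta^{-1}Y^{30}\rho^{14}\Pi^2\nu_1^{-18}\nu_2^{-15}\ll B^{15/2}+B^4\nu_1^4\nu_2^7.
\]
Finally $\nu_1^4\nu_2^7\le(\nu_1^6\nu_2^9)^{7/9}\le B^{14/3}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:upper} and \ref{thm:lower}}\label{sec:proofs}
\subsection{The upper bound}
To each form counted by $N(B)$ attach the class $\alpha$ of Section~\ref{sec:local}. It has type (I) or (II) by Proposition~\ref{prop:types}. Proposition~\ref{prop:local} allows us to apply Lemma~\ref{lem:degenerate} with $(n_1,n_2)=(1,\Delta)$ or $(\nu_1,\nu_2)$. After removing $\lesssim B^9$ forms, we may thus assume that $\Delta\le B^{2/3}$ or $\nu_1^6\nu_2^9\le B^6$, according to the type. Theorem~\ref{thm:upper} now follows from Propositions~\ref{prop:countI} and \ref{prop:countII}.\qed

\subsection{The lower bound}
Let $Q$ be a family of conics with smooth discriminant. For $c\neq0$, let $X_{c,Q}$ be the surface $w^2=c\disc Q$. As in Proposition~\ref{prop:types}, it carries the Brauer class $\alpha_c=(c,Q_0/x^2)$. The value of $\alpha_c$ at a point above $\bfx$ is $(c,Q(\bfv)(\bfx))$, for any $\bfv$ with $Q(\bfv)(\bfx)\neq0$. We need local conditions on $Q$ which control this value for all $c$ at once.

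\begin{lemma}\label{lem:examples}
Let $p$ be large. There are non-empty open sets $\mathcal U_p$ and $\mathcal U_p'$ of families over $\ZZ_p$ such that, for each $Q$ in either set and each $c\in\QQ_p^*$, the set $X_{c,Q}(\QQ_p)$ is non-empty and $\inv_p\alpha_c$ is constant on it. For $Q\in\mathcal U_p$, the constant is $1/2$ if $\QQ_p(\sqrt c)$ is the unramified quadratic extension, and is $0$ otherwise. For $Q\in\mathcal U_p'$ it is always $0$.
\end{lemma}

\begin{proof}
Let $u$ be a non-square unit and put $G=x^2-uz^2+puy^2$. Take for $\mathcal U_p$ the families with smooth discriminant which are sufficiently close to
\[
Q_0=x^2-puG,\quad Q_1=xy,\quad Q_2=y^2+pG,\qquad\disc Q=-pG(x^2-uy^2-puG).
\]
Let $\bfx$ be primitive. If $p$ divides $x$ and $y$, then $\disc Q(\bfx)\in u\QQ_p^{*2}$ and $\ord_pQ_2(\bfx)=1$. If $p$ divides $x$ and $z$, then $\disc Q(\bfx)\in\QQ_p^{*2}$. In all other cases $\ord_p\disc Q(\bfx)=1$, and one of $Q_0(\bfx),Q_2(\bfx)$ is a non-zero square. Both square classes of odd valuation occur, as one sees by taking $(x,z)=(1,0)$. These statements depend only on $Q$ modulo $p^3$, and they give the first assertion.

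Define $\mathcal U_p'$ in the same way, starting from
\[
Q_0=x^2,\quad Q_1=xy+pz^2,\quad Q_2=y^2,\qquad\disc Q=pz^2(2xy+pz^2).
\]
This discriminant represents all four square classes, which is an open condition. If $p$ divides $x$ and $y$, then $\disc Q(\bfx)$ is a non-zero square. Otherwise one of $Q_0(\bfx),Q_2(\bfx)$ is. In either case $\alpha_c$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k$ be an absolute constant, to be specified below. By Dirichlet's theorem there are distinct large primes $p_1,q_1,\dots,p_k,q_k$, all congruent to $1$ modulo $8\prod_{p\le p_0}p$, such that $(p_i/q_i)=-1$ and all other pairs are quadratic residues of each other. Let $S$ consist of these primes and the primes up to $p_0$. The integers
\[
c=\prod_{i=1}^kq_i^{a_i}p_i^{b_i},\qquad a_i,b_i\in\{0,1\},
\]
form a space $V\simeq\FF_2^{2k}$ modulo squares. Each is a square in $\RR$ and in $\QQ_p$ for $p\le p_0$.

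Choose a residue class in $\ZZ^{18}$, with modulus supported on $S$, and a small closed box $\mathcal B\subset\RR^{18}$, which ensure the following. The family $Q$ lies in $\mathcal U_{p_i}$ and in $\mathcal U'_{q_i}$ for each $i$. Its discriminant represents a non-zero square over $\RR$ and over $\QQ_p$ for $p\le p_0$. At infinity and at the primes of $S$, the forms $Q_0,Q_1,Q_2$ are linearly independent throughout the chosen compact sets.

The resultant $\Res Q$ of $Q_0,Q_1,Q_2$ is an absolutely irreducible form of degree $12$. For $p\notin S$, the density of its zeros modulo $p$ is at most $12/p$, and it equals $1/p+O(p^{-3/2})$ by the Lang--Weil estimate. We apply the fundamental lemma of the sieve \cite[Ch.~6]{FI10} to the points of our residue class in $H\mathcal B$. There is an absolute constant $\eta>0$, independent of $k$, such that for large $H$ there are $\gg H^{18}/\log H$ of these points for which no prime $p<H^\eta$ outside $S$ divides $\Res Q$. For them, $\Res Q$ has at most $13/\eta$ prime factors outside $S$. We take $k>13/\eta$.

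Let $\Sigma$ be the closed set of families for which the $Q_i$ are dependent or $\disc Q$ is geometrically a square. In odd characteristic, $\Sigma$ lies in the hypersurface $\Res Q=0$. Indeed, $\disc Q=G^2$ gives $Q_0Q_2=(Q_1-G)(Q_1+G)$, and unique factorisation then produces a common zero of the $Q_i$. The inclusion is strict, as the families with $Q_1=0$ show. So $\Sigma$ has codimension at least two. By Ekedahl's sieve in the form of \cite[Thm.~3.3]{Bha14}, only $O(H^{18-\eta}+H^{17})$ of our points lie in $\Sigma$ modulo a prime $p\ge H^\eta$. We discard them, together with the $O(H^{17})$ points with singular discriminant. The remaining $\gg H^{18}/\log H$ families avoid $\Sigma$ modulo every $p\notin S$.

Fix one of these families. The $c\in V$ which are squares modulo every prime factor of $\Res Q$ outside $S$ form a subspace $V'$ of dimension greater than $k$. The quadratic form
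\[
\Phi(c)=\sum_{i=1}^k(a_i^2+a_ib_i)
\]
on $V$ has non-degenerate polar form, so it cannot vanish on $V'$. Choose $c\in V'$ with $\Phi(c)=1$.

The surface $X_{c,Q}$ has real points and has $\QQ_p$-points for $p\in S$, by construction. For $p\notin S$ its reduction is geometrically integral, so it has a $\QQ_p$-point by Lang--Weil and Hensel's lemma. The invariant of $\alpha_c$ vanishes at every $p\notin S$: either $p\mid\Res Q$ and $c$ is a square in $\QQ_p$, or $c$ and some $Q(\bfv)(\bfx)$ are both units. It also vanishes at infinity, at $p\le p_0$ and at the $q_i$. At $p_i$ it equals $1/2$ exactly when $(a_i,b_i)=(1,0)$. Hence at every adelic point
\[
\sum_v\inv_v\alpha_c=\tfrac12\Phi(c)=\tfrac12.
\]
So $F=c\disc Q$ gives an obstructed surface, and $|F|\ll H^2$.

It remains to see that each $F$ arises $O(1)$ times. A representation $F=c\disc Q$ determines one of the $63$ pairs of conic classes on $X_F$, and this pair determines the space $L$ spanned by the $Q_i$. By our choice of residue class and the avoidance of $\Sigma$, the $Q_i$ generate a sublattice of bounded index in $L\cap\ZZ^6$. By the choice of $\mathcal B$, this sublattice has covolume $\asymp H^3$ and a basis of size $\asymp H$. Thus $L\cap\ZZ^6$ contains $O(1)$ vectors of size $O(H)$, and there are $O(1)$ possibilities for $Q$. Taking $H$ to be a small constant multiple of $B^{1/2}$ completes the proof.
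\end{proof}

\end{document}
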